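\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,mathtools}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\cS}{\mathcal S}
\newcommand{\oO}{\overline\Omega}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\inner}{\langle}{\rangle}

\title[Spectral multipliers for the Stokes operator]{Spectral multipliers for the Stokes operator with no-slip boundary condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the $L^q$ boundedness of functions of the Stokes operator with no-slip boundary condition on a bounded smooth domain of $\RR^n$, $n\ge2$. We prove H\"ormander's multiplier theorem for this operator, with the optimal smoothness threshold $n/2$, and the sharp $L^\infty$ bound for its spectral clusters. The proof passes through an auxiliary hyperbolic Stokes system. The pressure in this system is harmonic and is generated at the wall. This gives a substitute for finite speed of propagation, in the form of an energy estimate with Muckenhoupt weights.
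\end{abstract}
\maketitle

\section{Introduction}

Much of the mathematical theory of viscous incompressible flow in a container $\Omega\subset\RR^n$ rests on the Stokes operator $A$. Its eigenvalue problem is
\begin{equation}\label{eq:stokes}
\begin{cases}
-\Delta v+\nabla p=\lambda^2v&\text{in }\Omega,\\
\Div v=0&\text{in }\Omega,\\
v=0&\text{on }\p\Omega,
\end{cases}
\end{equation}
where $v$ is the velocity and $p$ is the pressure. Every bounded function $m$ defines a bounded operator $m(\sqrt A)$ on the solenoidal fields of $L^2$. The spectral multiplier problem asks how smooth $m$ must be for this operator to be bounded on $L^q$. It arises in several places:
1) the summation of expansions in Stokes eigenfields, which underlie Galerkin approximations \cite{FHR};
2) Littlewood--Paley decompositions that respect both incompressibility and the boundary condition;
3) the growth of the imaginary powers of $A$ \cite{Giga}.

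For the Laplacian on $\RR^n$, H\"ormander \cite{Ho} showed that more than $n/2$ derivatives in $L^2$ suffice. For the no-slip Stokes operator, the multiplier theorems known to us require $m$ to be holomorphic in a sector. In particular, they exclude every nonzero compactly supported multiplier. The obstacle is the pressure, which acts at a distance. In this paper we prove H\"ormander's theorem for $A$.

\subsection{Notations and main results}

Let $\Omega\subset\RR^n$, $n\ge2$, be a bounded connected open set with $C^\infty$ boundary. Let $L^q_\sigma$ be the closure in $L^q(\Omega;\mathbb C^n)$ of the space $C^\infty_{0,\sigma}$ of smooth, compactly supported, divergence-free fields. Let $P$ be the orthogonal projection onto $L^2_\sigma$. The Stokes operator $A=-P\Delta$, with domain $H^2\cap H^1_0\cap L^2_\sigma$, is positive and self-adjoint in $L^2_\sigma$, and has compact inverse.

Fix $\eta\in C_0^\infty((1/2,2))$ such that $\sum_{j\in\mathbb Z}\eta(2^{-j}\mu)=1$ for $\mu>0$. For a continuous function $m:(0,\infty)\to\mathbb C$ put
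\[
\norm{m}_{(s)}=\sup_{t>0}\norm{\eta\, m(t\,\cdot)}_{H^s(\RR)}.
\]

\begin{theorem}\label{thm:main}
Let $s>n/2$ and $1<q<\infty$. There is a constant $C=C(\Omega,s,q)$ such that
\begin{equation}\label{eq:main}
\norm{m(\sqrt A)Pf}_{L^q(\Omega)}\le C\norm{m}_{(s)}\norm{f}_{L^q(\Omega)}
\end{equation}
for all $m$ with $\norm{m}_{(s)}<\infty$ and all $f\in L^2\cap L^q$. If $s<n/2$, then \eqref{eq:main} fails for some $q\in(1,\infty)$.
\end{theorem}

The proof also gives the sharp pointwise bound for eigenfields.

\begin{theorem}\label{thm:cluster}
There is a constant $C=C(\Omega)$ such that
\[
\norm{1_{[\lambda,\lambda+1]}(\sqrt A)f}_{L^\infty(\Omega)}\le C\lambda^{(n-1)/2}\norm{f}_{L^2(\Omega)},\qquad \lambda\ge1,\ f\in L^2_\sigma.
\]
The exponent cannot be lowered.
\end{theorem}

\begin{corollary}\label{cor}
Let $1<q<\infty$ and $\vartheta=|1/q-1/2|$.
\begin{enumerate}
\item For every $\varepsilon>0$ we have $\norm{A^{i\tau}P}_{L^q\to L^q}\le C(1+|\tau|)^{n\vartheta+\varepsilon}$, $\tau\in\RR$.
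\item If $\delta>(n-1)\vartheta$, then the Bochner--Riesz means $(1-A/\lambda^2)_+^\delta P$ are bounded on $L^q$ uniformly in $\lambda$. They converge strongly to $P$ as $\lambda\to\infty$.
\end{enumerate}
\end{corollary}

\begin{remark}
The threshold $n/2$ is optimal for the whole range $1<q<\infty$. We do not determine the best $s$, or the best $\delta$, for a single fixed $q$. We make no claim for $q=1$ or $q=\infty$.
\end{remark}

\subsection{Comparison to previous literature}

Giga \cite{Giga} proved that the imaginary powers of $A$ are bounded on $L^q_\sigma$, with norm at most $C_\varepsilon e^{\varepsilon|\tau|}$. This was strengthened to a bounded $H^\infty$-calculus by Noll and Saal \cite{NS}; see also Abels and Terasawa \cite{AT}. Later work has enlarged the class of domains and of function spaces, for example \cite{KW,He}. As far as we know, Theorem \ref{thm:main} is the first multiplier theorem for $A$ on a general smooth bounded domain that requires only finitely many derivatives. We also know of no earlier proof of Theorem \ref{thm:cluster} or Corollary \ref{cor}.

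For the Dirichlet Laplacian, the analogues of our results are due to Grieser \cite{Gr}, Sogge \cite{So} and Xu \cite{Xu}. General multiplier theorems assume Gaussian or generalized Gaussian bounds for the semigroup \cite{DOS,Bl}, or finite speed of propagation \cite{CGT,COSY}. Kunstmann and Uhl \cite{KU} treated the Stokes operator with \emph{Hodge} boundary conditions in this way. In that case $P$ commutes with the Laplacian and no pressure appears. With the no-slip condition the kernels have algebraic tails, and in a half-space the resolvent is not even bounded on $L^1$ \cite{DHP}.

Our starting point is the paper of Kian, Oksanen and Zhao \cite{KOZ} on an inverse problem for the Navier--Stokes equations. They turn spectral information on $A$ into information on the hyperbolic system
\begin{equation}\label{eq:wave}
\p_t^2u-\Delta u+\nabla p=0,\qquad \Div u=0,\qquad u|_{\p\Omega}=0,
\end{equation}
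and then apply a method designed for the wave equation. Their key observation is that the pressure is harmonic away from the sources, so that its nonlocal effect can be controlled from the no-slip wall. They use this qualitatively, through unique continuation, to formulate a conditional finite speed of propagation.

We use the same observation quantitatively. A multiplier theorem has to account for waves reflected by the wall, and for these the pressure is in general felt throughout $\Omega$. We therefore replace a statement about supports by an inequality. Theorem \ref{thm:prop} says that for times $|t|\lesssim R$ the system \eqref{eq:wave} preserves, up to a constant, the energy measured with any $A_2$ weight that varies slowly at scale $R$. No theorem of \cite{KOZ} is used in the proofs.

Several other ingredients are classical. The system \eqref{eq:wave}, and the estimate of $\p_\nu u$ by a multiplier, go back to J.-L.~Lions \cite{Li}. The multiplier in Lemma \ref{lem:mor} is that of Morawetz \cite{Mo}, used for the Helmholtz equation by Perthame and Vega \cite{PV}. Deducing square function bounds from weighted inequalities is a standard device, applied to the Stokes resolvent by Fr\"ohlich \cite{Fr}. Combining such bounds with an $H^\infty$-calculus follows Kriegler and Weis \cite{KrW}.

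\subsection{Outline of the paper}

Section \ref{sec:pre} collects the known results that we use. Section \ref{sec:stat} estimates the pressure in terms of $\p_\nu v$ and proves a local energy inequality for the stationary system. Section \ref{sec:hyp} contains the weighted propagation estimate for \eqref{eq:wave} and a pointwise bound derived from it. The main results are proved in Section \ref{sec:proof}.

\section{Preliminaries}\label{sec:pre}

We write $\nu$ for the outer unit normal, $\sigma$ for surface measure, and $d(x)$ for the distance from $x$ to $\p\Omega$. Repeated indices are summed, and $\hat G(t)=\int e^{-it\tau}G(\tau)\,d\tau$. The notation $X\lesssim Y$ means $X\le CY$, where $C$ is independent of the frequencies, scales and functions involved. For $x\in\RR^n$, $z\in\p\Omega$ and $t>0$ we have
\begin{equation}\label{eq:geom}
\sigma(\p\Omega\cap B(x,t))\lesssim t^{n-1},\qquad \int_{\Omega\cap B(z,t)}d(y)^{-1/2}\,dy\lesssim t^{n-1/2}.
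\end{equation}

Let $\cS$ be the space of finite linear combinations of eigenfields of $A$. Its elements are smooth on $\oO$. We have $C^\infty_{0,\sigma}\subset D(A^k)\subset H^{2k}$ for all $k$, so $\cS$ is dense in every $L^q_\sigma$. For $v\in\cS$ there is a pressure $p\in C^\infty(\oO)$, unique up to a constant, such that $-\Delta v+\nabla p=Av$. It is harmonic. On $\p\Omega$ we have $\p_iv=\nu_i\p_\nu v$, and hence
\begin{equation}\label{eq:tang}
\nu\cdot\p_\nu v=\Div v=0\quad\text{on }\p\Omega.
\end{equation}
Let $v\in\cS$ be real, let $Y$ be a $C^1$ vector field, and let $h$ be a $C^1$ function on $\oO$. Integration by parts and \eqref{eq:tang} give
\begin{align}
-\int_\Omega\Delta v\cdot(Y\cdot\nabla v)&=\int_\Omega\Big(\p_iY_j\,\p_iv\cdot\p_jv-\tfrac12(\Div Y)|\nabla v|^2\Big)-\frac12\int_{\p\Omega}(Y\cdot\nu)|\p_\nu v|^2,\label{eq:rel1}\\
\int_\Omega\nabla h\cdot(Y\cdot\nabla v)&=-\int_\Omega h\,\p_iY_j\,\p_jv_i.\label{eq:rel2}
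\end{align}

We use the following four known facts.

\smallskip
(F1) For $1<q<\infty$, $P$ extends to a bounded projection of $L^q$ onto $L^q_\sigma$ \cite{FM}.

\smallskip
(F2) For $1<q<\infty$ and $0<\theta<\pi$, we have $\norm{b(A)}_{L^q_\sigma\to L^q_\sigma}\lesssim\sup|b|$ for bounded holomorphic functions $b$ on the sector $|\arg z|<\theta$ \cite{NS,AT}. Put $\psi(\mu)=\mu^2e^{-\mu^2}$. Applying this to $b(z)=\sum_j\pm4^{-j}ze^{-4^{-j}z}$ with $\theta=\pi/4$, and using Khintchine's inequality, we get
\begin{equation}\label{eq:LP}
\norm[\Big]{\Big(\sum_{j}|\psi(2^{-j}\sqrt A)f|^2\Big)^{1/2}}_{L^q}\lesssim\norm f_{L^q},\qquad f\in\cS.
\end{equation}

\smallskip
(F3) The Neumann function $\Gamma(x,z)$ of the Laplacian is smooth on $\oO\times\oO$ off the diagonal, and satisfies \cite{Sol}
\[
|\nabla_z\Gamma(x,z)|\lesssim|x-z|^{1-n},\qquad|\nabla_x\nabla_z\Gamma(x,z)|\lesssim|x-z|^{-n}.
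\]

\smallskip
(F4) There is $r_0\in(0,1]$ with the following property. For $k\ge0$, $x\in\oO$, $0<r\le r_0$ and $v\in\cS$,
\[
\sum_{i\le k+2}r^i\norm{\nabla^iv}_{L^2(\Omega\cap B(x,r/2))}\le C_k\Big(\sum_{i\le k}r^{i+2}\norm{\nabla^iAv}+\norm{v}+r\norm{\nabla v}\Big),
\]
where the norms on the right are in $L^2(\Omega\cap B(x,r))$. This is the scaled form of the local interior and boundary estimates for the stationary Stokes system \cite[Sections IV.4, IV.5]{Ga}, with the pressure removed by Ne\v cas's inequality. Iterating it $n$ times and using Sobolev's embedding, we obtain
\begin{equation}\label{eq:bern}
|v(x)|^2\lesssim r^{-n}\sum_{k=0}^nr^{4k}\int_{\Omega\cap B(x,r)}\big(|A^kv|^2+r^2|\nabla A^kv|^2\big).
\end{equation}

\smallskip
We turn to weights. Let $M$ be the Hardy--Littlewood maximal operator on $\RR^n$. If $W$ is a Muckenhoupt $A_2$ weight, then $M$ is bounded on $L^2(W)$ and on $L^2(W^{-1})$, with norm controlled by the $A_2$ constant of $W$ \cite[Chapter 7]{Du}.

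\begin{definition}
Let $0<R\le1$ and $K\ge1$. A positive function $W\in C^1(\RR^n)$ is \emph{$(R,K)$-admissible} if its $A_2$ constant is at most $K$ and $|\nabla W|\le KW/R$.
\end{definition}

We write $\norm v_W^2=\int_\Omega|v|^2W\,dx$ and $\norm g_{W,\p\Omega}^2=\int_{\p\Omega}|g|^2W\,d\sigma$. Constants in estimates involving $W$ may depend on $K$, but not otherwise on $W$, and not on $R$. For each $R$ we fix a maximal $R$-separated set $\{x_i\}\subset\oO$. The balls $B_i=B(x_i,R)$ cover $\oO$, and the balls $B(x_i,5R)$ have bounded overlap. An admissible $W$ is comparable to $W(x_i)$ on $B(x_i,5R)$.

\begin{lemma}\label{lem:weights}
Let $1<\gamma<\infty$, and let $w\in L^\gamma(\Omega)$ be nonnegative, nonzero, and extended by zero. Put $W_*=(M(w^\gamma))^{1/\gamma}$. There is $K=K(n,\gamma)$ such that for every $R\in(0,1]$ there is an $(R,K)$-admissible weight $W_R$ with
\[
W_R\le KW_*\ \text{ a.e.},\qquad\int_{B(x,R)}w\le KR^nW_R(x)\quad\text{for all }x.
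\]
\end{lemma}

\begin{proof}
By the Coifman--Rochberg theorem \cite[Theorem 7.7]{Du}, $MW_*\le C(n,\gamma)W_*$. Let $\phi(x)=(1+|x|^2)^{-n}$ and $W_R=W_**R^{-n}\phi(\cdot/R)$. Then $W_R\lesssim MW_*\lesssim W_*$. Convolving the inequality $MW_*\lesssim W_*$ gives $MW_R\lesssim W_R$, so $W_R\in A_1\subset A_2$ uniformly in $R$. The gradient bound follows from $|\nabla\phi|\le n\phi$. The last inequality follows from $w\le W_*$.
\end{proof}

\section{Stationary Stokes system}\label{sec:stat}

We first show that the pressure is generated by $\p_\nu v$ at the wall. We split it into a local part and a slowly varying tail.

\begin{lemma}\label{lem:pressure}
Let $0<R\le1$, $v\in\cS$ and $g=\p_\nu v$. The pressure of $v$ can be written as $p=p_0+p_1$, where $p_0,p_1\in C^\infty(\oO)$ depend linearly on $v$, are real if $v$ is real, and satisfy the following estimates. For all $x_0\in\oO$,
\begin{equation}\label{eq:p0}
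\int_{\Omega\cap B(x_0,2R)}\frac{|p_0(x)|^2}{|x-x_0|}\,dx\lesssim\int_{\p\Omega\cap B(x_0,4R)}|g|^2\,d\sigma.
\end{equation}
For every $(R,K)$-admissible $W$,
\begin{equation}\label{eq:pW}
R^{-2}\norm{p_0}_W^2+\norm{\nabla p_1}_W^2\lesssim R^{-1}\norm g_{W,\p\Omega}^2.
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Representation.} Let $\varphi\in C^\infty(\oO)$ be real. The field $Av$ is orthogonal to gradients, and $\Delta v_i=\p_j(\p_jv_i-\p_iv_j)$. Using \eqref{eq:tang}, we find
\[
\int_\Omega\nabla p\cdot\nabla\varphi=\int_\Omega\Delta v\cdot\nabla\varphi=\int_{\p\Omega}g\cdot\nabla\varphi\,d\sigma.
\]
Take for $\varphi$ the Neumann potential of an arbitrary test function of mean zero. It follows that, with a suitable choice of the additive constant,
\[
p(x)=\int_{\p\Omega}\nabla_z\Gamma(x,z)\cdot g(z)\,d\sigma(z),\qquad x\in\Omega.
\]
Fix a real $\zeta\in C_0^\infty(B(0,2))$ with $\zeta=1$ on $B(0,1)$. Define $p_0$ and $p_1$ by inserting $\zeta((x-z)/R)$ and $1-\zeta((x-z)/R)$, respectively, in this integral. Then $p_1$, and hence $p_0=p-p_1$, is smooth on $\oO$. By (F3),
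\begin{equation}\label{eq:kern}
|p_0(x)|\lesssim\int_{|x-z|<2R}\frac{|g(z)|\,d\sigma(z)}{|x-z|^{n-1}},\qquad|\nabla p_1(x)|\lesssim\int_{\p\Omega}\frac{|g(z)|\,d\sigma(z)}{(R+|x-z|)^{n}}.
\end{equation}

\textbf{The local part.} Put $Ig(x)=\int_{\p\Omega}|x-z|^{1-n}|g(z)|\,d\sigma(z)$. To prove \eqref{eq:p0}, it suffices to show that
\begin{equation}\label{eq:SW}
\int_\Omega|x-x_0|^{-1}|Ig(x)|^2\,dx\lesssim\norm g_{L^2(\p\Omega)}^2\qquad\text{for all }g\in L^2(\p\Omega),
\end{equation}
and to apply this to the restriction of $g$ to $B(x_0,4R)$. For $j\in\mathbb Z$ let $S_j=\{2^j\le|x-x_0|<2^{j+1}\}$ and $g_j=g1_{S_j}$. We claim that
\begin{equation}\label{eq:shell}
2^{-j/2}\norm{Ig_k}_{L^2(\Omega\cap S_j)}\lesssim2^{-(n-1)|j-k|/2}\norm{g_k}_{L^2(\p\Omega)}.
\end{equation}
If $|j-k|\ge2$, then $|x-z|\gtrsim2^{\max(j,k)}$ for $x\in S_j$ and $z\in S_k$. The claim then follows from the Cauchy--Schwarz inequality and \eqref{eq:geom}. If $|j-k|\le1$, we use $\int_{\p\Omega}|x-z|^{1/2-n}\,d\sigma(z)\lesssim d(x)^{-1/2}$ to get
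\[
|Ig_k(x)|^2\lesssim d(x)^{-1/2}\int_{\p\Omega}|x-z|^{3/2-n}|g_k(z)|^2\,d\sigma(z).
\]
By \eqref{eq:geom} and a dyadic decomposition,
\[
\int_{\Omega\cap B(z,2^{j+3})}d(x)^{-1/2}|x-z|^{3/2-n}\,dx\lesssim2^j.
\]
This proves \eqref{eq:shell}, and \eqref{eq:SW} follows by Young's inequality on $\ell^2(\mathbb Z)$.

In particular, $\int_{\Omega\cap B_i}|p_0|^2\lesssim R\int_{\p\Omega\cap B(x_i,4R)}|g|^2$. Multiplying by $W(x_i)$ and summing over $i$ gives the bound for $p_0$ in \eqref{eq:pW}.

\textbf{The tail.} Let $x\in\Omega$, $z\in\p\Omega$ and $t=R+|x-z|$. Since $t\le1+\operatorname{diam}\Omega$, the set $\Omega\cap B(z,t)$ contains a ball of radius $ct$ on which $ct\le d(y)\le t$. Here $c>0$ depends only on $\Omega$. For $y$ in this ball, both $x$ and $z$ belong to $B^y:=B(y,3d(y)/c)$. Hence
\[
(R+|x-z|)^{-n}\lesssim\int_{\{y\in\Omega:\ d(y)\ge cR\}}d(y)^{-2n}\,1_{B^y}(x)\,1_{B^y}(z)\,dy.
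\]
Put $G(x)=R^{-n}\int_{\p\Omega\cap B(x,R)}|g|\,d\sigma$. If $d(y)\ge cR$, then $d(y)^{-n}\int_{\p\Omega\cap B^y}|g|\,d\sigma\lesssim MG(y)$. By \eqref{eq:kern}, every $h\ge0$ supported in $\Omega$ therefore satisfies
\[
\int_\Omega h\,|\nabla p_1|\lesssim\int_{\RR^n}Mh\,MG\lesssim\norm h_{L^2(W^{-1})}\norm G_{L^2(W)}.
\]
Finally, the Cauchy--Schwarz inequality, \eqref{eq:geom} and the slow variation of $W$ give $\norm G_{L^2(W)}^2\lesssim R^{-1}\norm g_{W,\p\Omega}^2$. Duality completes the proof.
\end{proof}

The next lemma says that an approximate eigenfield cannot concentrate on a small ball, wherever that ball lies. Given $R$, $\tau\in\RR$ and $v\in\cS$, we put $e=(A-\tau^2)v$ and define a measure on $\oO$ by
\begin{equation}\label{eq:mu}
d\mu_{v,\tau}=\Big(R^{-1}\big(\tau^2|v|^2+|\nabla v|^2\big)+R|e|^2+R|\nabla p_1|^2\Big)\,dx+|\p_\nu v|^2\,d\sigma.
\end{equation}

\begin{lemma}\label{lem:mor}
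There is $\kappa=\kappa(\Omega)\ge1$ such that, if $0<r\le R\le1$, $r|\tau|\ge\kappa$, $x_0\in\oO$ and $v\in\cS$, then
\[
\int_{\Omega\cap B(x_0,r)}\big(\tau^2|v|^2+|\nabla v|^2\big)\lesssim r\,\mu_{v,\tau}(B(x_0,4R)).
\]
\end{lemma}

\begin{proof}
We may assume that $v$ is real. The constants below do not depend on $\kappa\ge1$. Write $B=B(x_0,R)$, $2B=B(x_0,2R)$, $\mathfrak m=\mu_{v,\tau}(B(x_0,4R))$, and
\[
\rho=(r^2+|x-x_0|^2)^{1/2},\qquad a=r^2\rho^{-3}.
\]
Let $\Pi$ be the orthogonal projection onto $(x-x_0)^\perp$. The Hessian of $\rho$ is
\[
H=\rho^{-1}\Pi+a(1-\Pi),\qquad\text{and }H\ge a.
\]
Put
\[
J=\int_{\Omega\cap B}H_{ij}\,\p_iv\cdot\p_jv,\qquad Q=\tau^2\int_{\Omega\cap B}a|v|^2.
\]
We record three estimates. By \eqref{eq:p0} and the assumption $r|\tau|\ge\kappa$,
\begin{equation}\label{eq:m1}
\int_{\Omega\cap2B}\rho^{-1}p_0^2\lesssim\mathfrak m,\qquad\int_{\Omega\cap B}\rho^{-3}|v|^2\le\kappa^{-2}Q.
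\end{equation}
Since $\Div v=0$, we have $H_{ij}\p_jv_i=(\rho^{-1}-a)\Pi_{ij}\p_jv_i$. Only angular derivatives of $v$ appear here, so
\begin{equation}\label{eq:m2}
\int_{\Omega\cap B}\rho\,|H_{ij}\p_jv_i|^2\lesssim J.
\end{equation}

Let $\chi(x)=\zeta((x-x_0)/R)$, where we take $0\le\zeta\le1$. Put $Y=\chi\nabla\rho$ and $Zv=Y\cdot\nabla v+\frac12(\Div Y)v$. Multiply the equation
\begin{equation}\label{eq:helm}
-\Delta v-\tau^2v+\nabla p_0=e-\nabla p_1
\end{equation}
by $Zv$ and integrate. Using $\int v\cdot Zv=0$, \eqref{eq:rel1} and \eqref{eq:rel2}, we obtain
\begin{align*}
\int_\Omega\p_iY_j\,\p_iv\cdot\p_jv={}&\frac14\int_\Omega(\Delta\Div Y)|v|^2+\frac12\int_{\p\Omega}(Y\cdot\nu)|\p_\nu v|^2\\
&+\int_\Omega p_0\Big(\p_iY_j\,\p_jv_i+\tfrac12v\cdot\nabla\Div Y\Big)+\int_\Omega(e-\nabla p_1)\cdot Zv.
\end{align*}
The boundary term is $O(\mathfrak m)$. So is the last term, because $|Zv|\lesssim|\nabla v|+|\tau||v|$. On $2B\setminus B$ we have $|\nabla^kY|\lesssim R^{-k}$ and $R^{-1}\le|\tau|$, so by \eqref{eq:m1} this region contributes $O(\mathfrak m)$ to every integral. On $B$ we have $\p_iY_j=H_{ij}$, $|\nabla\Div Y|\lesssim\rho^{-2}$ and $|\Delta\Div Y|\lesssim\rho^{-3}$. Thus \eqref{eq:m1} and \eqref{eq:m2} give
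\[
J\lesssim\mathfrak m+\kappa^{-2}Q+\mathfrak m^{1/2}\big(J^{1/2}+\kappa^{-1}Q^{1/2}\big),
\]
and therefore $J\lesssim\mathfrak m+\kappa^{-2}Q$.

Next we multiply \eqref{eq:helm} by $\chi av$. This gives
\[
\tau^2\int_\Omega\chi a|v|^2=\int_\Omega\Big(\chi a|\nabla v|^2-\tfrac12\Delta(\chi a)|v|^2-p_0\,v\cdot\nabla(\chi a)+\chi a(\nabla p_1-e)\cdot v\Big).
\]
On $B$ we have $a\le|\tau|$, $|\nabla a|\lesssim\rho^{-2}$ and $|\Delta a|\lesssim\rho^{-3}$. On $2B\setminus B$ we have $|\nabla^k(\chi a)|\lesssim R^{-1-k}$. The same estimates as before yield $Q\lesssim J+\mathfrak m+\kappa^{-2}Q$.

For $\kappa$ large, the two inequalities imply $J+Q\lesssim\mathfrak m$. The lemma follows, since $H\ge a\ge(3r)^{-1}$ on $B(x_0,r)$.
\end{proof}

\section{Auxiliary hyperbolic Stokes problem}\label{sec:hyp}

In this section a \emph{wave} is a solution of $\p_t^2u+Au=0$ with $u(0),\p_tu(0)\in\cS$. It solves \eqref{eq:wave}, where $p(t)$ is the pressure of $u(t)$. If $u$ is a wave, so is $A^ku$. For an $(R,K)$-admissible weight $W$ we define
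\[
E[u](t)=\norm{\p_tu(t)}_W^2+\norm{\nabla u(t)}_W^2+R^{-2}\norm{u(t)}_W^2.
\]
The following theorem is our substitute for finite speed of propagation.

\begin{theorem}\label{thm:prop}
There is $C=C(\Omega,K)$ such that for every $R\in(0,1]$, every $(R,K)$-admissible $W$ and every wave $u$,
\begin{gather}
E[u](t)\le Ce^{C|t|/R}E[u](0),\qquad t\in\RR,\label{eq:prop}\\
\int_{-2R}^{2R}\norm{\p_\nu u(t)}_{W,\p\Omega}^2\,dt\le CE[u](0).\label{eq:hidden}
\end{gather}
\end{theorem}

\begin{proof}
We may assume that $u$ is real. Write $E=E[u](t)$ and $b=\norm{\p_\nu u(t)}_{W,\p\Omega}^2$. Split $p(t)=p_0+p_1$ by Lemma \ref{lem:pressure}. Then
\begin{equation}\label{eq:pb}
R^{-1}\norm{p_0}_W+\norm{\nabla p_1}_W\lesssim(b/R)^{1/2}.
\end{equation}

Multiply \eqref{eq:wave} by $W\p_tu$. The field $\p_tu$ is divergence-free and vanishes on $\p\Omega$, so
\[
\frac12\frac d{dt}\big(\norm{\p_tu}_W^2+\norm{\nabla u}_W^2\big)=\int_\Omega\big(-\nabla W\cdot\nabla u+p_0\nabla W-W\nabla p_1\big)\cdot\p_tu.
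\]
The derivative of $R^{-2}\norm u_W^2$ is at most $E/R$. By \eqref{eq:pb} we get
\begin{equation}\label{eq:E}
E'\lesssim E/R+(bE/R)^{1/2}.
\end{equation}

To control $b$, fix a smooth vector field $X$ on $\oO$ that equals $\nu$ on $\p\Omega$. Put $Y=WX$. Since $R\le1$, we have $|\nabla Y|\lesssim W/R$. The quantity
\[
V(t)=\int_\Omega\p_tu\cdot(Y\cdot\nabla u)
\]
satisfies $|V|\le C_1E$, where $C_1=\sup|X|$. Multiply \eqref{eq:wave} by $Y\cdot\nabla u$. Using \eqref{eq:rel1}, and \eqref{eq:rel2} with $h=p_0$, we obtain
\begin{align*}
\frac b2=V'&+\int_\Omega\Big(\tfrac12(\Div Y)\big(|\p_tu|^2-|\nabla u|^2\big)+\p_iY_j\,\p_iu\cdot\p_ju\Big)\\
&+\int_\Omega\Big(\nabla p_1\cdot(Y\cdot\nabla u)-p_0\,\p_iY_j\,\p_ju_i\Big).
\end{align*}
The first integral is $O(E/R)$. The second is $O((bE/R)^{1/2})$ by \eqref{eq:pb}. Absorbing $b$, we arrive at
\begin{equation}\label{eq:b}
b\le4V'+CE/R.
\end{equation}

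Let $\varepsilon=1/(8C_1)$. By \eqref{eq:E} and \eqref{eq:b},
\[
E'\le\varepsilon b+CE/R\le4\varepsilon V'+C'E/R.
\]
The function $\tilde E=E-4\varepsilon V$ lies between $E/2$ and $3E/2$, and satisfies $\tilde E'\le2C'\tilde E/R$. Gr\"onwall's inequality gives \eqref{eq:prop} for $t\ge0$, and time reversal gives it for $t\le0$. Integrating \eqref{eq:b} over $[-2R,2R]$ then gives \eqref{eq:hidden}.
\end{proof}

We apply this to $u=A^{-1/2}\sin(t\sqrt A)f$ with $f\in\cS$. It gives $\norm{\cos(t\sqrt A)f}_W\lesssim e^{C|t|/R}\norm f_W$. The even function $\psi_k(\mu)=\mu^{2k}\psi(\mu)$ has a Fourier transform with Gaussian decay, and
\[
\psi_k(\sqrt A/\lambda)=\frac1{2\pi}\int\hat\psi_k(t)\cos(t\sqrt A/\lambda)\,dt.
\]
Consequently, for $\lambda R\ge1$ and $0\le k\le n$,
\begin{equation}\label{eq:psi}
\lambda^{-2k}\norm{A^k\psi(\sqrt A/\lambda)f}_W\lesssim\norm f_W.
\end{equation}

We now combine Theorem \ref{thm:prop} with Lemma \ref{lem:mor}. Put $\lambda_0=4\kappa/r_0$ and $I_\lambda=\{\tau\in\RR:\lambda/4\le|\tau|\le4\lambda\}$.

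\begin{proposition}\label{prop:point}
Let $\lambda\ge\lambda_0$ and $4\kappa/\lambda\le R\le1$. Let $W$ be $(R,K)$-admissible, let $u$ be a wave, and let $\chi\in C_0^\infty((-2,2))$. Define
\[
v(\tau)=\int e^{-it\tau}\chi(t/R)u(t)\,dt.
\]
Then
\[
\int_{I_\lambda}\sum_iW(x_i)\sup_{\Omega\cap B_i}|v(\tau)|^2\,d\tau\lesssim\norm\chi_{C^2}^2\,\lambda^{n-3}\sum_{k=0}^n\lambda^{-4k}E[A^ku](0).
\]
\end{proposition}

\begin{proof}
Let $r=4\kappa/\lambda$. Then $r\le\min(R,r_0)$, and $r|\tau|\ge\kappa$ for $\tau\in I_\lambda$. Note that $v(\tau)\in\cS$. For $x\in\Omega\cap B_i$, apply \eqref{eq:bern}, and then Lemma \ref{lem:mor} with $x_0=x$ to each field $A^kv(\tau)$. This gives
\[
|v(\tau,x)|^2\lesssim\lambda^{n-3}\sum_{k=0}^n\lambda^{-4k}\mu_{A^kv(\tau),\tau}(B(x_i,5R)).
\]
Multiply by $W(x_i)$ and sum over $i$. The field $A^kv(\tau)$ is obtained from the wave $A^ku$ in the same way as $v(\tau)$ is obtained from $u$. It is therefore enough to show that
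\begin{equation}\label{eq:planch}
\int_\RR\Big(\int_{\oO}W\,d\mu_{v(\tau),\tau}\Big)\,d\tau\lesssim\norm\chi_{C^2}^2E[u](0).
\end{equation}

By \eqref{eq:pW}, the term with $\nabla p_1$ in \eqref{eq:mu} is controlled by the boundary term. Put $U(t)=\chi(t/R)u(t)$. The field $e(\tau)=(A-\tau^2)v(\tau)$ is the Fourier transform of
\[
\p_t^2U+AU=R^{-2}\chi''(t/R)u+2R^{-1}\chi'(t/R)\p_tu.
\]
By Plancherel's theorem, the left side of \eqref{eq:planch} is at most a constant times
\begin{align*}
&\int\Big(R^{-1}\big(\norm{\p_tU}_W^2+\norm{\nabla U}_W^2\big)+R\norm{\p_t^2U+AU}_W^2+\norm{\p_\nu U}_{W,\p\Omega}^2\Big)\,dt\\
&\qquad\lesssim\norm\chi_{C^2}^2\int_{-2R}^{2R}\big(R^{-1}E[u](t)+\norm{\p_\nu u(t)}_{W,\p\Omega}^2\big)\,dt.
\end{align*}
Now \eqref{eq:planch} follows from Theorem \ref{thm:prop}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Weighted estimate for one dyadic block}

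\begin{proposition}\label{prop:block}
Let $s>n/2$ and $\lambda\ge\lambda_0$. Let $\gamma$, $w$ and $W_*$ be as in Lemma \ref{lem:weights}. If $F\in H^s(\RR)$ is supported in $[1/2,2]$, then for all $f\in\cS$
\[
\int_\Omega\big|F(\sqrt A/\lambda)\psi(\sqrt A/\lambda)f\big|^2w\le C(\Omega,s,\gamma)\norm F_{H^s}^2\int_\Omega|f|^2W_*.
\]
\end{proposition}

\begin{proof}
Put $g=\psi(\sqrt A/\lambda)f$ and $u(t)=A^{-1/2}\sin(t\sqrt A)g$. The function $G(\tau)=\tau F(|\tau|/\lambda)$ is odd, and $\hat G\in L^1$. Hence
\begin{equation}\label{eq:FG}
F(\sqrt A/\lambda)g=\frac i{2\pi}\int\hat G(t)u(t)\,dt.
\end{equation}

\textbf{Decomposition in time.} Fix an integer $L\ge s$, and put $T_l=2^l\cdot4\max(\kappa,L)/\lambda$ for $l\ge0$. Choose $\beta_0,\beta\in C_0^\infty((-2,2))$, with $\beta=0$ on $[-1/2,1/2]$, such that
\[
\beta_0(t/T_0)+\sum_{l\ge1}\beta(t/T_l)=1,\qquad t\in\RR.
\]
Let $G_0=G$ and $\chi_0=\beta_0$. For $l\ge1$ define $G_l$ and $\chi_l$ by
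\[
\hat G_l(t)=(e^{it/T_l}-1)^L\hat G(t),\qquad\chi_l(t)=(e^{it}-1)^{-L}\beta(t).
\]
The function $\chi_l$ is smooth and is the same for all $l\ge1$. The function $G_l$ is a finite difference of $G$ of order $L$ with step $1/T_l$. Since $L/T_l\le\lambda/4$, it is supported in $I_\lambda$. From $|e^{it}-1|^L\lesssim|t|^s$ and Plancherel's theorem we get, for all $l\ge0$,
\begin{equation}\label{eq:Gl}
\norm{G_l}_{L^2}\lesssim2^{-ls}\lambda^{3/2}\norm F_{H^s}.
\end{equation}
Formula \eqref{eq:FG} becomes
\begin{equation}\label{eq:sum}
F(\sqrt A/\lambda)g=\frac i{2\pi}\sum_{l\ge0}\int_{I_\lambda}G_l(\tau)v_l(\tau)\,d\tau,\qquad v_l(\tau)=\int e^{-it\tau}\chi_l(t/T_l)u(t)\,dt.
\end{equation}
We claim that
\begin{equation}\label{eq:vl}
\int_{I_\lambda}\int_\Omega|v_l(\tau)|^2w\,dx\,d\tau\lesssim\lambda^{n-3}T_l^n\int_\Omega|f|^2W_*.
\end{equation}

\textbf{Short times.} Suppose that $T_l\le1$. Take $R=T_l$, and take $W=W_R$ from Lemma \ref{lem:weights}. Then
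\[
\int_\Omega|v_l(\tau)|^2w\lesssim R^n\sum_iW(x_i)\sup_{\Omega\cap B_i}|v_l(\tau)|^2.
\]
Since $u(0)=0$, estimate \eqref{eq:psi} gives
\begin{equation}\label{eq:E0}
\lambda^{-4k}E[A^ku](0)=\lambda^{-4k}\norm{A^kg}_W^2\lesssim\norm f_W^2\lesssim\int_\Omega|f|^2W_*.
\end{equation}
Thus \eqref{eq:vl} follows from Proposition \ref{prop:point}.

\textbf{Long times.} Suppose that $T_l>1$. Take $R=1$ and $W=W_1$. This weight is comparable to a constant on $\Omega$. Conservation of the unweighted energy and Poincar\'e's inequality give $E[A^ku](t)\lesssim E[A^ku](0)$ for all $t$, and \eqref{eq:E0} still holds.

By a partition of unity, write $\chi_l(t/T_l)$ as a sum of $O(T_l)$ functions $\chi^{(j)}(t-j)$, $j\in\mathbb Z$, with $\chi^{(j)}\in C_0^\infty((-2,2))$ uniformly bounded in $C^2$. Apply Proposition \ref{prop:point} to each translated wave $u(\cdot+j)$ and use the triangle inequality. This gives \eqref{eq:vl} with $T_l^2$ in place of $T_l^n$, which suffices because $n\ge2$.

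\textbf{Conclusion.} By \eqref{eq:sum}, the Cauchy--Schwarz inequality in $\tau$, \eqref{eq:Gl} and \eqref{eq:vl},
\[
\Big(\int_\Omega|F(\sqrt A/\lambda)g|^2w\Big)^{1/2}\lesssim\norm F_{H^s}\sum_{l\ge0}2^{-ls}(\lambda T_l)^{n/2}\Big(\int_\Omega|f|^2W_*\Big)^{1/2}.
\]
Since $\lambda T_l\lesssim2^l$ and $s>n/2$, the series converges.
\end{proof}

\subsection{Summation of the blocks}

We prove \eqref{eq:main}. By Sobolev's embedding, $\sup|m|\lesssim\norm m_{(s)}$, which settles the case $q=2$. By (F1), duality and density, we may assume that $q>2$ and $f\in\cS$.

The part of $m$ given by $\sum_{2^j<\lambda_0}\eta(2^{-j}\mu)m(\mu)$ involves only a fixed finite set of smooth eigenfields. The corresponding operator has norm $\lesssim\sup|m|$ on $L^q$. Let $m'$ be the rest of $m$. For $2^j\ge\lambda_0$ put
\[
F_j(\mu)=\eta(\mu)\psi(\mu)^{-3}m(2^j\mu),\qquad\Psi_j=\psi(2^{-j}\sqrt A),\qquad\Theta_j=F_j(2^{-j}\sqrt A)\Psi_j.
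\]
Then $\norm{F_j}_{H^s}\lesssim\norm m_{(s)}$ and $m'(\sqrt A)=\sum_j\Psi_j\Theta_j\Psi_j$ on $\cS$.

Let $\alpha$ be the exponent conjugate to $q/2$, and fix $\gamma\in(1,\alpha)$. If $w\ge0$ and $\norm w_{L^\alpha(\Omega)}=1$, then $\norm{W_*}_{L^\alpha}\lesssim1$ by the maximal theorem. For $f_j\in\cS$, Proposition \ref{prop:block} and H\"older's inequality give
\[
\int_\Omega\sum_j|\Theta_jf_j|^2w\lesssim\norm m_{(s)}^2\int_\Omega\sum_j|f_j|^2W_*\lesssim\norm m_{(s)}^2\norm[\Big]{\Big(\sum_j|f_j|^2\Big)^{1/2}}_{L^q}^2.
\]
Take $f_j=\Psi_jf$, take the supremum over $w$, and use \eqref{eq:LP}. We obtain
\[
\norm[\Big]{\Big(\sum_j|\Theta_j\Psi_jf|^2\Big)^{1/2}}_{L^q}\lesssim\norm m_{(s)}\norm f_{L^q}.
\]
For $h\in\cS$, this estimate and \eqref{eq:LP} in $L^{q'}$ yield
\[
|\inner{m'(\sqrt A)f,h}|=\Big|\sum_j\inner{\Theta_j\Psi_jf,\Psi_jh}\Big|\lesssim\norm m_{(s)}\norm f_{L^q}\norm h_{L^{q'}}.
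\]
By (F1) and the density of $\cS$ in $L^{q'}_\sigma$, this proves \eqref{eq:main}.

\subsection{Optimality of the threshold}

We transplant the usual Euclidean example, in the spirit of \cite{KST}. Suppose that \eqref{eq:main} holds for some $s$ and $q$. We may assume $s>1/2$, since $\norm m_{(s)}$ increases with $s$ and $n/2>1/2$.

Fix a real field $f\in C^\infty_{0,\sigma}(\RR^n)$ whose Fourier transform does not vanish identically on the unit sphere. Let $\chi$ be a real even Schwartz function such that $\hat\chi$ is supported in $(-1,1)$ and equals $1$ on $[-1/2,1/2]$. For $T\ge1$ put
\[
m_T(\mu)=\chi(T(\mu-1))+\chi(T(\mu+1)).
\]
Then $\norm{m_T}_{(s)}\lesssim T^{s-1/2}$, and $\hat m_T$ is supported in $[-T,T]$.

Fix $x_*\in\Omega$ and let $f_\lambda=f(\lambda(\cdot-x_*))$. For $\lambda$ large, the solution of the free wave equation with data $(f_\lambda,0)$ is divergence-free and compactly supported in $\Omega$ when $|t|\le T/\lambda$. It therefore solves \eqref{eq:wave} with $p=0$ on this time interval. Hence $m_T(\sqrt A/\lambda)f_\lambda=(m_T(|D|)f)_\lambda$, and \eqref{eq:main} implies
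\[
\norm{m_T(|D|)f}_{L^q(\RR^n)}\lesssim T^{s-1/2}.
\]
On the other hand, stationary phase on the sphere gives, for $T/4\le|x|\le T/2$,
\[
m_T(|D|)f(x)=c_nT^{-1}|x|^{-(n-1)/2}\operatorname{Re}\Big(e^{i|x|-i(n-1)\pi/4}\hat f(x/|x|)\Big)+O(T^{-(n+3)/2}),
\]
with $c_n\ne0$. The $L^q$ norm is therefore at least $cT^{n/q-(n+1)/2}$ for large $T$. It follows that $s\ge n(1/q-1/2)$. If $s<n/2$, this is false for $q$ close to $1$. The proof of Theorem \ref{thm:main} is complete. \qed

\subsection{Spectral clusters and summation methods}

\begin{proof}[Proof of Theorem \ref{thm:cluster}]
For $\lambda<\lambda_0$ only finitely many eigenfields are involved, so assume $\lambda\ge\lambda_0$. Let $f$ be in the range of $1_{[\lambda,\lambda+1]}(\sqrt A)$. Choose a nonzero even $\chi\in C_0^\infty((-1,1))$ with $\chi\ge0$. Then $\hat\chi\ge c>0$ on $[-1,1]$, so
\[
a(\mu):=\int_\lambda^{\lambda+1}\hat\chi(\tau-\mu)\,d\tau\ge c\qquad\text{for }\mu\in[\lambda,\lambda+1].
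\]
Put $g=a(\sqrt A)^{-1}f$, and apply Proposition \ref{prop:point} with $R=1$, $W=1$ and $u(t)=e^{it\sqrt A}g$. Here $v(\tau)=\hat\chi(\tau-\sqrt A)g$, so $f=\int_\lambda^{\lambda+1}v(\tau)\,d\tau$. Moreover $E[A^ku](0)\lesssim\lambda^{4k+2}\norm f_{L^2}^2$. Hence
\[
\norm f_{L^\infty}^2\le\int_\lambda^{\lambda+1}\norm{v(\tau)}_{L^\infty}^2\,d\tau\lesssim\lambda^{n-1}\norm f_{L^2}^2.
\]

If the bound held with an exponent $\delta\ge0$, then $\sqrt A$ would have $O(\lambda^{2\delta})$ eigenvalues in $[\lambda,\lambda+1]$. By Weyl's law for the Stokes operator \cite{Me}, the number of its eigenvalues below $\lambda$ is comparable to $\lambda^n$ for large $\lambda$. This forces $\delta\ge(n-1)/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The case $q=2$ is clear, so let $q\ne2$. The function $m(\mu)=\mu^{2i\tau}$ satisfies $\norm m_{(s)}\lesssim(1+|\tau|)^s$. Interpolate between the bound $1$ on $L^2$ and Theorem \ref{thm:main} on $L^{q_0}$, with $s$ close to $n/2$ and $q_0$ close to $1$ or $\infty$. The interpolation parameter tends to $2\vartheta$, which gives (1).

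If $\operatorname{Re}\delta>(n-1)/2$, choose $s\in(n/2,\operatorname{Re}\delta+1/2)$. The norm $\norm{\cdot}_{(s)}$ of $(1-\mu^2/\lambda^2)_+^\delta$ is independent of $\lambda$ and grows at most polynomially in $\operatorname{Im}\delta$. For $\operatorname{Re}\delta=0$ the means are contractions on $L^2$. Stein's interpolation theorem gives the uniform bound in (2). Convergence is clear on $\cS$, and extends to $L^q$ by density and (F1).
\end{proof}

\end{document}
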